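# Classification of KK-contractible and $\mathcal Z_0$-stable C\*-algebras without simplicity or the UCT

Claude

*Autonomous unpublished manuscript*

**Abstract.** Simple, non-unital, KK-contractible C\*-algebras of finite nuclear dimension are classified by their scaled trace cones. We extend this theorem to arbitrary ideal structure. We also classify all separable nuclear $\mathcal Z_0$-stable C\*-algebras by scaled trace cones and ideal-related KK-theory, without the UCT. The second result is new even for simple algebras. Both are reduced to the known classifications of $\mathcal O_\infty$-stable and $\mathcal W$-stable algebras, by means of an absorption theorem and a gluing theorem.

## 1. Introduction

All C\*-algebras are separable, apart from those built from multiplier algebras. Ideals are closed and two-sided, and $\otimes$ is the minimal tensor product. We write $\mathbb K$ for the compact operators, $\mathcal Z$ for the Jiang–Su algebra, $\mathcal W$ for the Razak–Jacelon algebra, and $\mathcal Z_0$ for the stably projectionless analogue of $\mathcal Z$ from [GL2]. An algebra $A$ is *$D$-stable* if $A\cong A\otimes D$, and *KK-contractible* if $KK(A,A)=0$.

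Let $T(A)$ be the topological cone of all lower semicontinuous traces $A_+\to[0,\infty]$ [ERS]. Its *scale* is $\Sigma_A(\tau)=d_\tau(a)=\lim_n\tau(a^{1/n})$, where $a$ is a strictly positive contraction.

The idempotents of $T(A)$ are the traces $\tau_I$ that vanish on an ideal $I$ and are infinite elsewhere. So a cone isomorphism $\gamma:T(A)\to T(B)$ induces an isomorphism $\gamma_\#$ of ideal lattices, given by $\gamma(\tau_I)=\tau_{\gamma_\#I}$. This makes $A$ and $B$ into C\*-algebras over $X=\operatorname{Prim}A$. We call them *KK-equivalent along $\gamma$* if they are $KK(X)$-equivalent. For simple algebras this is ordinary KK-equivalence.

### Previous results

- Gong and Lin [GL1], and Elliott and Niu [EN], classified simple stably projectionless KK-contractible algebras of finite nuclear dimension by traces and scale. The published version is [EGLN, Theorem 7.5]. By [CE], finite nuclear dimension can be replaced by nuclearity and $\mathcal Z$-stability.
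- Assuming the UCT, Gong and Lin classified simple nuclear $\mathcal Z_0$-stable algebras [GL2], and later all simple nuclear stably projectionless $\mathcal Z$-stable algebras [GL4].
- Without the UCT, Castillejos, Debets and Szabó [CDS] proved that simple nuclear $\mathcal Z_0$-stable algebras are isomorphic if they are trace-preservingly *homotopy* equivalent. Schafhauser's KK-rigidity theorem [Sc] concerns unital simple algebras and assumes that an embedding inducing the equivalence is given.
- For non-simple algebras, Kirchberg classified the stable nuclear $\mathcal O_\infty$-stable ones by ideal-related KK-theory; see [Ga1]. A September 2026 preprint of OpenAI [OA] answers a question of Robert by showing that $T(A)$ determines $A\otimes\mathcal W\otimes\mathbb K$ for nuclear $A$. That theorem applies after tensoring with $\mathcal W\otimes\mathbb K$. It does not say which algebras absorb $\mathcal W$.

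### New results

The first theorem removes simplicity from the main theorem of [GL1, EGLN].

**Theorem A.** *Let $A$ and $B$ be nuclear $\mathcal Z$-stable C\*-algebras all of whose ideals are KK-contractible.*

1. *$A\otimes\mathbb K\cong B\otimes\mathbb K$ if and only if $T(A)\cong T(B)$.*
2. *If neither has a nonzero unital quotient, then $A\cong B$ if and only if $(T(A),\Sigma_A)\cong(T(B),\Sigma_B)$.*
3. *If both are unital, then $A\cong B$ if and only if $T(A)\cong T(B)$.*

*In each case every isomorphism of invariants is induced by an isomorphism of algebras.*

It rests on a characterization of $\mathcal W$-absorption that needs neither nuclearity nor exactness.

**Theorem B.** *For any separable C\*-algebra $A$, the following are equivalent:*

- *(i) $A\otimes\mathcal O_\infty$ is $\mathcal O_2$-stable;*
- *(ii) $A\otimes\mathcal Z\otimes\mathbb K\cong A\otimes\mathcal W\otimes\mathbb K$.*

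*If $A$ is nuclear, they hold if and only if every ideal of $A$ is KK-contractible. In general, $A\cong A\otimes\mathcal W$ if and only if $A$ is $\mathcal Z$-stable, satisfies (i), and has no nonzero unital quotient.*

The algebras in Theorem A(2) are therefore $\mathcal W$-stable, and hence $\mathcal Z_0$-stable. The next theorem extends that classification to arbitrary KK-theory.

**Theorem C.** *Let $A$ and $B$ be nuclear and $\mathcal Z_0$-stable. Then $A\cong B$ if and only if there is an isomorphism $\gamma:(T(A),\Sigma_A)\to(T(B),\Sigma_B)$ along which $A$ and $B$ are KK-equivalent. The isomorphism can be chosen to induce $\gamma$. Without the scales, the same statement holds for stable isomorphism.*

**Corollary D.** *Two simple nuclear $\mathcal Z_0$-stable C\*-algebras are isomorphic if and only if they are KK-equivalent and have isomorphic scaled trace cones.*

Corollary D removes the UCT from the $\mathcal Z_0$-stable classification in [GL2]. It also replaces the homotopy equivalence in [CDS] by a KK-equivalence.

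**Dependence on [OA].** The non-simple cases of Theorems A and C use the main theorem of the preprint [OA], stated as (P7) below, which we do not reprove. Theorem B, Corollary D and the gluing theorem (Theorem 5.3) do not use it.

**Method.** Two representations of $\mathcal O_\infty$ on Fock space, familiar from Pimsner's work [Pi], transfer information from $B\otimes\mathcal O_\infty$ to matrices over $B$. This gives stable existence and uniqueness results in the style of Lin and of Dadarlat–Eilers [DE], with no fullness hypothesis. The extra summands are then absorbed in $\mathcal Z$ or $\mathcal Z_0$.

## 2. Preliminaries

### 2.1 Maps

Write $E^\dagger$ for the forced unitization of $E$. Let $U(1+E)$ be the group of unitaries in $1+E$, and let $U_0(1+E)$ be its identity component.

A *map from $A$ to $B$* is a completely positive contraction $A\to B\otimes\mathbb K$. It is a *homomorphism* if it is multiplicative. We identify $B$ with $B\otimes e_{11}$, and we identify all separable infinite-dimensional Hilbert spaces by arbitrary unitaries. Maps then have:

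- direct sums $\varphi+\psi$ and multiples $k\varphi$;
- tensor products $\varphi\otimes\psi$, which distribute over sums;
- composites $\psi\varphi=(\psi\otimes\mathrm{id}_{\mathbb K})\circ\varphi$.

We reorder tensor factors without comment when this is unambiguous.

For a finite set $F\subset A$, define the pseudometric
$$d_F(\varphi,\psi)=\inf_u\max_{a\in F}\|u\varphi(a)u^*-\psi(a)\|,$$
where $u$ ranges over the unitaries of $M(B\otimes\mathbb K)$. It does not depend on the identifications of Hilbert spaces.

Write $\varphi\simeq\psi$ if $d_F(\varphi,\psi)=0$ for all $F$. For sequences, write $\varphi_n\approx\psi_n$ if $d_F(\varphi_n,\psi_n)\to0$ for all $F$. This holds in particular when $\varphi_n\simeq\psi_n$ for every $n$. Since an isometry on a Hilbert space is a strong limit of unitaries, $\varphi+0\simeq\varphi$.

**Lemma 2.1.**

1. *In the definition of $d_F$ one may restrict to $u\in U_0(1+B\otimes\mathbb K)$. Hence $d_F(\chi\varphi,\chi\psi)\le d_F(\varphi,\psi)$ for every homomorphism $\chi$.*
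2. *The relation $\approx$ is preserved by adding or tensoring with any sequence of maps, by precomposing with a fixed map, and by postcomposing with any sequence of homomorphisms.*
3. *If $(\varphi_n)$ is asymptotically multiplicative and Cauchy for every $d_F$, then $\varphi_n\approx\varphi$ for some homomorphism $\varphi$.*
4. *Homomorphisms modulo $\simeq$ form a category. A homomorphism is invertible in it exactly when it is equivalent to the restriction of an isomorphism $A\otimes\mathbb K\to B\otimes\mathbb K$.*

*Proof.* (1) Choose isometries $s_k,t_k\in M(\mathbb K)$ with $s_ks_k^*+t_kt_k^*=1$, where $s_k$ fixes the first $k$ basis vectors. The unitaries $s_kus_k^*+t_ku^*t_k^*$ converge strictly to $u$. Each is homotopic to $1$, so it is a product of exponentials. Finally, $\exp(ih)$ is the strict limit of $\exp(ie_mhe_m)$ for an approximate unit $(e_m)$ of $B\otimes\mathbb K$.

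(2) Use the unitaries $u_n\oplus1$ and $u_n\otimes1$. By contractivity, it suffices to check convergence on elementary tensors. Postcomposition follows from (1).

(3) Take increasing finite sets $F_k$ with dense union, and a subsequence with $d_{F_k}(\varphi_{n_k},\varphi_{n_{k+1}})<2^{-k}$. After successive conjugations the subsequence converges pointwise. Its limit is the required homomorphism.

(4) Composition is well defined by (2). The rest is Elliott's intertwining argument [Rø1, Corollary 2.3.4]. ∎

For a homomorphism $\varphi$ from $A$ to $B$ and $\tau\in T(B)$, put $\tau\varphi=(\tau\otimes\operatorname{Tr})\circ\varphi$. For an ideal $I$ of $A$, let $\varphi_\#(I)\otimes\mathbb K$ be the ideal generated by $\varphi(I)$. Both $\tau\varphi$ and $\varphi_\#$ depend only on the class of $\varphi$.

If $D$ is simple and nuclear, we identify the ideals of $A$ and of $A\otimes D$ through $I\mapsto I\otimes D$. If $\tau_D$ is a tracial state on $D$, then $\tau\otimes\tau_D$ denotes the trace $\tau\circ(\mathrm{id}\otimes\tau_D)$. The unital inclusions of $\mathbb C$ in $\mathcal O_\infty$ and in $\mathcal Z$ are denoted by $\eta$ and $\eta_{\mathcal Z}$.

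### 2.2 Quoted results

**(P1) The models.** The algebras $\mathcal Z$, $\mathcal W$ and $\mathcal Z_0$ are simple $\mathcal Z$-stable inductive limits of one-dimensional NCCW complexes with trivial $K_1$. They have stable rank one. Each has a tracial state which is, up to scalars, its only densely finite lower semicontinuous trace. The algebras $\mathcal W$ and $\mathcal Z_0$ are stably projectionless, $K_0(\mathcal W)=0$, and $K_0(\mathcal Z_0)=\mathbb Z$ with zero trace pairing. Moreover
$$\mathcal W\otimes\mathcal W\cong\mathcal W\otimes\mathcal Z_0\cong\mathcal W,\qquad \mathcal Z_0\otimes\mathcal Z_0\cong\mathcal Z_0$$
by [Na, Corollary 6.2] and [GL2, Corollary 13.4].

**(P2) Robert's theorem** [Ro1, Theorem 1.0.1]. Let $R$ be a one-dimensional NCCW complex with trivial $K_1$, or a sequential inductive limit of such. Let $E$ have stable rank one, and let $s_R,s_E$ be strictly positive elements. Every Cu-morphism $\mathrm{Cu}^\sim(R)\to\mathrm{Cu}^\sim(E)$ sending $[s_R]$ below $[s_E]$ is induced by a $*$-homomorphism $R\to E$, unique up to approximate unitary equivalence.

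For $D\in\{\mathcal Z,\mathcal W,\mathcal Z_0\}$, [RS, Theorem 6.11] gives
$$\mathrm{Cu}^\sim(D)=\mathrm{Cu}^\sim(D\otimes\mathbb K)=K_0(D)\sqcup(-\infty,\infty].$$
An element outside $K_0(D)$ is identified with its value at $\tau_D$. For $x\in K_0(D)$ and $t\in(-\infty,\infty]$, the mixed sum is $x+t=\tau_D(x)+t$. Also, $t\le x$ if and only if $t\le\tau_D(x)$, and $x\le t$ if and only if $\tau_D(x)<t$.

**(P3) Strong self-absorption** [TW]. Let $D\in\{\mathcal Z,\mathcal O_\infty,\mathcal O_2\}$. If $E$ is $D$-stable, then $\mathrm{id}_E\otimes1_D$ is approximately unitarily equivalent to an isomorphism. Any two unital $*$-homomorphisms from $D$ to a unital $D$-stable algebra are approximately unitarily equivalent. $D$-stability passes to hereditary subalgebras.

**(P4) Properties of $\mathcal Z$.** If $E$ is $\mathcal Z$-stable, then $\mathrm{Cu}(E)$ is almost unperforated [Rø2]. If $E$ is also exact, and $d_\tau(x)\le c\,d_\tau(y)$ for all $\tau\in T(E)$ and some $0<c<1$, then $x\le y$ in $\mathrm{Cu}(E)$ [ERS, §§4 and 6]. Each dimension-drop algebra $Z_{p,p+1}$ embeds unitally in $\mathcal Z$. For each $n$ there is a contractive order zero map $\psi:M_n\to\mathcal Z$ with $1-\psi(1)\precsim\psi(e_{11})$ [Rø2, RW].

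**(P5) $\mathcal O_2$-stable algebras.** If $A$ is nuclear and $B$ is $\mathcal O_2$-stable, then homomorphisms $\varphi,\psi$ from $A$ to $B$ with $\varphi_\#=\psi_\#$ satisfy $\varphi\simeq\psi$ [KR, Theorem 4.5]. A nuclear $\mathcal O_\infty$-stable algebra is $\mathcal O_2$-stable if and only if all its ideals are KK-contractible [Ga2].

**(P6) Kirchberg's classification** [Ga1, Theorems B, D and G]. Let $A$ and $B$ be stable, nuclear and $\mathcal O_\infty$-stable, with both ideal lattices identified with the open sets of $X$. If they are $KK(X)$-equivalent, there is an isomorphism respecting these identifications. Also,
$$\mathcal O_\infty\otimes\mathcal W\cong\mathcal O_2\otimes\mathbb K,\qquad \mathcal O_\infty\otimes\mathcal Z_0\cong\mathcal O_\infty\otimes\mathbb K,$$
and nonzero endomorphisms of $\mathcal O_\infty\otimes\mathbb K$ are determined up to $\simeq$ by $K_0$.

**(P7) $\mathcal W$-stabilizations.** Let $A$ and $B$ be nuclear, and let $\gamma:T(A)\to T(B)$ be an isomorphism of topological cones. Then there is an invertible homomorphism $\alpha$ from $A\otimes\mathcal W$ to $B\otimes\mathcal W$ such that
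$$(\gamma(\tau)\otimes\tau_{\mathcal W})\alpha=\tau\otimes\tau_{\mathcal W}\qquad(\tau\in T(A)).$$
For simple algebras this follows from [EGLN, Theorem 7.5] and [CE], or from (P6) in the traceless case. In general it is [OA, Theorem 1.1], with the refinement stated after it.

### 2.3 Homomorphisms between the models

Elements of $\mathrm{Cu}^\sim(D)$ are differences $[a]-n[1]$ with $a\in(D^\dagger\otimes\mathbb K)_+$. In stable rank one, such an element comes from $K_0(D)$ exactly when $0$ is isolated in the spectrum of $a$. Injective homomorphisms preserve spectra, so they send elements outside $K_0$ to elements outside $K_0$.

By (P2), the classes of nonzero homomorphisms between $\mathcal W$ and $\mathcal Z_0$, and of their nonzero endomorphisms, therefore correspond bijectively to pairs consisting of a map on $K_0$ and a trace-scaling factor $r>0$. We fix:

- $\kappa_{m,r}$ from $\mathcal Z_0$ to $\mathcal Z_0$, acting by $m\in\mathbb Z$ on $K_0$ and scaling the trace by $r$;
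- $i$ from $\mathcal Z_0$ to $\mathcal W$, preserving the trace;
- $j_r$ from $\mathcal W$ to $\mathcal Z_0$, scaling the trace by $r$.

Then
$$\kappa_{m,r}+\kappa_{m',r'}\simeq\kappa_{m+m',r+r'},\qquad \kappa_{1,1}\simeq\mathrm{id},\qquad \kappa_{0,r}\simeq j_ri.\tag{2.1}$$
By (P2) we may also fix a trace-preserving embedding $\iota:\mathcal W\to\mathcal Z$.

**Lemma 2.2.**

1. *Two trace-preserving homomorphisms between algebras isomorphic to $\mathcal W$ are equivalent.*
2. *If $\alpha$ is a homomorphism into $B\otimes\mathcal W$, the class of $\alpha\otimes\kappa_{m,r}$ does not depend on $m$.*
3. *If $\beta$ is a homomorphism into $B\otimes\mathcal O_\infty$, the class of $\beta\otimes\kappa_{m,r}$ does not depend on $r$.*
4. *Let $R$ be a one-dimensional NCCW complex with $K_*(R)=0$. Every embedding $h:R\to\mathcal Z$ satisfies $h\simeq\iota g$ for some homomorphism $g$ from $R$ to $\mathcal W$.*

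*Proof.* Part (1) was just observed.

Since $\mathcal W\otimes\mathcal Z_0\cong\mathcal W$, the class of $\mathrm{id}_{\mathcal W}\otimes\kappa_{m,r}$ depends only on $r$. By (P6), the class of $\mathrm{id}_{\mathcal O_\infty}\otimes\kappa_{m,r}$ depends only on $m$. Tensor these with $\mathrm{id}_B$, and precompose with $\alpha\otimes\mathrm{id}_{\mathcal Z_0}$ or $\beta\otimes\mathrm{id}_{\mathcal Z_0}$. This gives (2) and (3).

For (4), $\mathrm{Cu}^\sim(\iota)$ is an order embedding onto $\{0\}\sqcup(-\infty,\infty]$. It preserves increasing suprema, so it reflects suprema and compact containment. Since $K_0(R)=0$ and $h$ is injective, $\mathrm{Cu}^\sim(h)$ takes values in this image. Thus $\mathrm{Cu}^\sim(\iota)^{-1}\mathrm{Cu}^\sim(h)$ is a Cu-morphism. Lift it to $g:R\to\mathcal W\otimes\mathbb K$ by (P2). The uniqueness part of (P2) gives $h\simeq\iota g$. ∎

## 3. From $\mathcal O_\infty$ to matrices

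Let $\mathcal F$ be the full Fock space over $\ell^2$, with vacuum projection $e$ and creation operators $L_1,L_2,\dots$. Define representations of $\mathcal O_\infty=C^*(s_1,s_2,\dots)$ by
$$\pi_0(s_n)=L_n,\qquad \pi_1(s_n)=L_n(1-e).$$
Then $\pi_0(1)=1$, $\pi_1(1)=1-e$, and $\pi_0-\pi_1$ takes compact values.

Put $\mathcal T=\pi_0(\mathcal O_\infty)+\mathbb K(\mathcal F)$. The quotient map $q:\mathcal T\to\mathcal O_\infty$ satisfies $q\pi_0=q\pi_1=\mathrm{id}$.

Fix projections $e=P_0\le P_1\le\cdots$ increasing strongly to $1$, with $P_k$ of rank $k+1$. We use the following *truncation*: for any $C$, a unitary in $1+C\otimes\mathbb K(\mathcal F)$ is a norm limit of unitaries in $1+C\otimes P_k\mathbb K(\mathcal F)P_k$. These commute with $1\otimes P_k$.

**Lemma 3.1 (stable uniqueness).** *Let $\varphi,\psi$ be maps from $A$ to $B$ with $d_F(\varphi\otimes\eta,\psi\otimes\eta)<\varepsilon$. Then for all sufficiently large $k$,*
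$$d_F\big((k+1)\varphi,\ \psi+k\varphi\big)<2\varepsilon.$$
*Consequently, if $\varphi_n\otimes\eta\approx\psi_n\otimes\eta$, there are $k_n\ge1$ with $(k_n+1)\varphi_n\approx\psi_n+k_n\varphi_n$.*

*Proof.* Put $E=B\otimes\mathbb K$. Choose $u\in U(1+E\otimes\mathcal O_\infty)$ with
$$\|u(\varphi(a)\otimes1)u^*-\psi(a)\otimes1\|<\varepsilon\qquad(a\in F).$$
For $l=0,1$, let $u_l=1+(\mathrm{id}\otimes\pi_l)(u-1)\in U(1+E\otimes\mathcal T)$. The unitary $u_1$ acts as the identity on $1\otimes e$. Applying $\mathrm{id}\otimes\pi_l$ therefore gives, for $a\in F$,
$$\|u_0(\varphi(a)\otimes1)u_0^*-\psi(a)\otimes1\|<\varepsilon,$$
$$\big\|u_1\big(\psi(a)\otimes e+\varphi(a)\otimes(1-e)\big)u_1^*-\psi(a)\otimes1\big\|<\varepsilon.$$
The unitary $v=u_1^*u_0$ lies in $1+E\otimes\mathbb K(\mathcal F)$, and
$$\|v(\varphi(a)\otimes1)v^*-\psi(a)\otimes e-\varphi(a)\otimes(1-e)\|<2\varepsilon.$$
For all large $k$, truncating $v$ preserves these finitely many strict inequalities. Compressing by $1\otimes P_k$ proves the first assertion. The second follows by a diagonal argument. ∎

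**Lemma 3.2 (stable existence).** *Let $\Psi,\Psi'$ be homomorphisms from $A$ to $B\otimes\mathcal O_\infty$. Let $\Phi$ be a homomorphism from $A$ to $B$ with $\Psi+\Psi'\simeq\Phi\otimes\eta$. Then there are asymptotically multiplicative maps $\chi_n$ from $A$ to $B$ and integers $k_n\ge1$ such that*
$$\chi_n\otimes\eta\approx\Psi+k_n(\Phi\otimes\eta).$$

*Proof.* Consider the unital $*$-homomorphisms $\rho_0,\rho_1:\mathcal O_\infty\to\mathcal T\otimes\mathcal O_\infty$ given by
$$\rho_0(x)=\pi_0(x)\otimes1,\qquad \rho_1(x)=\pi_1(x)\otimes1+e\otimes x.$$
By (P3) there are unitaries $w_m'$ with $\operatorname{Ad}(w_m')\rho_0\to\rho_1$ pointwise. The unital endomorphism $Q=(\pi_0q)\otimes\mathrm{id}$ satisfies $Q\rho_0=Q\rho_1=\rho_0$. Hence $\operatorname{Ad}(Q(w'_m))\rho_0\to\rho_0$, and so
$$w_m:=w_m'Q(w_m')^*\in U(1+\mathbb K(\mathcal F)\otimes\mathcal O_\infty),\qquad \operatorname{Ad}(w_m)\rho_0\to\rho_1.\tag{3.1}$$

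Fix $F$ and $\varepsilon$. Let $E=M_2(B\otimes\mathbb K)$, and let $p\in M(E)$ be the first diagonal projection. Regard $\Psi$ and $\Psi'$ as taking values in the two diagonal corners of $E\otimes\mathcal O_\infty$, and $\Phi$ as taking values in $E$. Choose $u\in U(1+E\otimes\mathcal O_\infty)$ with
$$\|u(\Psi(a)+\Psi'(a))u^*-\Phi(a)\otimes1\|<\varepsilon\qquad(a\in F).$$
Put $\Psi_l=(\mathrm{id}\otimes\pi_l)\Psi$, $\Psi'_l=(\mathrm{id}\otimes\pi_l)\Psi'$ and $u_1=1+(\mathrm{id}\otimes\pi_1)(u-1)$. Then
$$\|u_1(\Psi_1(a)+\Psi_1'(a))u_1^*-\Phi(a)\otimes(1-e)\|<\varepsilon\qquad(a\in F).\tag{3.2}$$
Define the $*$-homomorphism
$$\Lambda=\operatorname{Ad}(u_1)\circ(\Psi_0+\Psi_1'):A\to E\otimes\mathcal T.$$

Let $\Psi^e(a)\in E\otimes\mathcal T\otimes\mathcal O_\infty$ be $\Psi(a)$ with $e$ inserted in the middle factor. Put $z_m=p\otimes w_m+(1-p)\otimes1$. By (3.1),
$$z_m\big((\Psi_0+\Psi_1')(a)\otimes1\big)z_m^*\longrightarrow\Psi^e(a)+(\Psi_1+\Psi_1')(a)\otimes1.$$
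The unitary $V=(u_1\otimes1)z_m(u_1\otimes1)^*$ lies in $1+M(E)\otimes\mathbb K(\mathcal F)\otimes\mathcal O_\infty$. Conjugation by $u_1\otimes1$ fixes $\Psi^e(a)$. So (3.2) gives, for large $m$,
$$\|V(\Lambda(a)\otimes1)V^*-\Psi^e(a)-\Phi(a)\otimes(1-e)\otimes1\|<\varepsilon\qquad(a\in F).$$
Truncate $V$ and compress by $P_k$ for large $k$. The map $\chi=(1\otimes P_k)\Lambda(\cdot)(1\otimes P_k)$ then satisfies
$$d_F\big(\chi\otimes\eta,\ \Psi+k(\Phi\otimes\eta)\big)<\varepsilon.$$
Letting $F$ grow and $\varepsilon\to0$ gives $(\chi_n)$. This sequence is asymptotically multiplicative because each $\Psi+k_n(\Phi\otimes\eta)$ is a homomorphism. ∎

## 4. Absorbing $\mathcal W$

**Theorem 4.1.** *If $A\otimes\mathcal O_\infty$ is $\mathcal O_2$-stable, then the homomorphism $\theta=\mathrm{id}_A\otimes\iota$ from $A\otimes\mathcal W$ to $A\otimes\mathcal Z$ is invertible.*

*Proof.* **Step 1: losing one summand.** By (P5), $\mathrm{id}_{\mathcal O_2}\simeq2\,\mathrm{id}_{\mathcal O_2}$. The same then holds for the identity of any $\mathcal O_2$-stable algebra. Hence $\mathrm{id}_A\otimes\eta\simeq(2\,\mathrm{id}_A)\otimes\eta$. Lemma 3.1 gives
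$$d_F\big((k+1)\,\mathrm{id}_A,\ k\,\mathrm{id}_A\big)\longrightarrow0\qquad(k\to\infty)\tag{4.1}$$
for every finite $F\subset A$.

**Step 2: moving $A\otimes1$ into $A\otimes\mathcal W$.** Fix $F$ and $\varepsilon$, and put $E=A\otimes\mathbb K\supset A$. Let $f\in M_p$ and $f'\in M_{p+1}$ be projections of corank one. For large $p$, (4.1) and Lemma 2.1(1) give $u\in U_0(1+E\otimes M_p)$ and $u'\in U_0(1+E\otimes M_{p+1})$ with
$$\|u(a\otimes1_p)u^*-a\otimes f\|<\varepsilon,\qquad \|u'(a\otimes1_{p+1})u'^*-a\otimes f'\|<\varepsilon\qquad(a\in F).$$

Recall that
$$Z_{p,p+1}=\{x\in C([0,1],M_p\otimes M_{p+1}):x(0)\in M_p\otimes1,\ x(1)\in1\otimes M_{p+1}\}.$$
It contains the one-dimensional NCCW complex
$$R=\{x\in Z_{p,p+1}:x(0)=\lambda f\otimes1,\ x(1)=\lambda 1\otimes f'\text{ for some }\lambda\in\mathbb C\}.$$
The projections $f\otimes1$ and $1\otimes f'$ have ranks $p^2-1$ and $p^2$. So the exponential map of the extension
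$$0\to C_0((0,1),M_{p(p+1)})\to R\to\mathbb C\to0$$
is an isomorphism, and $K_*(R)=0$.

View $u$ and $u'$ in $U_0(1+E\otimes M_p\otimes M_{p+1})$. Join them by a path $U_t$ that equals $u$ for $t\le1/3$ and $u'$ for $t\ge2/3$. This path is an element $U\in U(1+E\otimes Z_{p,p+1})$. Put $c_0(t)=(1-3t)_+$ and $c_1(t)=(3t-2)_+$, and define
$$s(a)(t)=c_0(t)\,a\otimes f\otimes1+c_1(t)\,a\otimes1\otimes f'+\big(1-c_0(t)-c_1(t)\big)U_t(a\otimes1)U_t^*.$$
Then $s:A\to E\otimes R$ is a completely positive contraction, and $\|s(a)-U(a\otimes1)U^*\|<\varepsilon$ for $a\in F$.

Take a unital embedding $h:Z_{p,p+1}\to\mathcal Z$. By Lemma 2.2(4), $h|_R\simeq\iota g$ for some $g$. The map $\sigma=(\mathrm{id}_A\otimes g)s$ satisfies $\theta\sigma\simeq(\mathrm{id}_A\otimes h)s$, so $d_F(\theta\sigma,\mathrm{id}_A\otimes\eta_{\mathcal Z})<\varepsilon$.

Varying $F$ and $\varepsilon$, we obtain maps $\sigma_n$ from $A$ to $A\otimes\mathcal W$ with
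$$\theta\sigma_n\approx\mathrm{id}_A\otimes\eta_{\mathcal Z}.\tag{4.2}$$
They are asymptotically multiplicative because $\theta$ is injective.

**Step 3: the other composite.** Put $\zeta=\mathrm{id}_{A\otimes\mathcal W}\otimes\eta_{\mathcal Z}$, which is invertible by (P3). By Lemma 2.2(1), the two homomorphisms $\mathcal W\otimes\mathcal W\to\mathcal W\otimes\mathcal Z$ given by
$$w\otimes w'\mapsto w\otimes\iota(w'),\qquad w\otimes w'\mapsto w'\otimes\iota(w)$$
are equivalent. Tensor them with $\mathrm{id}_A$ and precompose with $\sigma_n\otimes\mathrm{id}_{\mathcal W}$. The first gives $\sigma_n\otimes\iota=(\sigma_n\otimes\mathrm{id}_{\mathcal Z})\theta$. The second gives $(\theta\sigma_n)\otimes\mathrm{id}_{\mathcal W}$, with the factors $\mathcal Z$ and $\mathcal W$ interchanged. By (4.2),
$$(\sigma_n\otimes\mathrm{id}_{\mathcal Z})\theta\approx\zeta.\tag{4.3}$$

**Step 4: convergence.** Fix $F$ and $\varepsilon$. For every large $m$ we have $d_F(\theta\sigma_m,\mathrm{id}_A\otimes\eta_{\mathcal Z})<\varepsilon$, witnessed by some $v\in U(1+A\otimes\mathcal Z\otimes\mathbb K)$. Keep $m$ fixed.

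The maps $\sigma_n\otimes\mathrm{id}_{\mathcal Z\otimes\mathbb K}$ are asymptotically multiplicative. So the distance from $1+(\sigma_n\otimes\mathrm{id})(v-1)$ to the unitaries tends to zero, and
$$\limsup_n d_F\big((\sigma_n\otimes\mathrm{id}_{\mathcal Z})\theta\sigma_m,\ \zeta\sigma_n\big)\le\varepsilon.$$
By (4.3), $\limsup_nd_F(\zeta\sigma_m,\zeta\sigma_n)\le\varepsilon$. Since $\zeta$ is invertible, $(\sigma_n)$ is Cauchy. Lemma 2.1(3) gives a homomorphism $\sigma$ with
$$\theta\sigma\simeq\mathrm{id}_A\otimes\eta_{\mathcal Z},\qquad(\sigma\otimes\mathrm{id}_{\mathcal Z})\theta\simeq\zeta.$$

The second relation shows that $\theta$ has a left inverse. The first shows that $\theta\otimes\mathrm{id}_{\mathcal Z}$ has a right inverse, since $\eta_{\mathcal Z}\otimes\mathrm{id}_{\mathcal Z}$ is invertible. Finally,
$$(\theta\otimes\mathrm{id}_{\mathcal Z})\zeta\simeq(\mathrm{id}_{A\otimes\mathcal Z}\otimes\eta_{\mathcal Z})\theta,$$
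where $\zeta$ and $\mathrm{id}_{A\otimes\mathcal Z}\otimes\eta_{\mathcal Z}$ are invertible. So $\theta$ also has a right inverse. ∎

## 5. Gluing $\mathcal W$ and $\mathcal O_\infty$

The next proof decomposes $\mathrm{id}_{\mathcal Z_0}$ into summands of opposite sign in $K_0$, an idea from [GL2] and [CDS]. Lemma 3.1 replaces the homotopy used in [CDS].

**Theorem 5.1 (uniqueness).** *Let $\varphi_n,\psi_n$ be maps from $A$ to $B$ such that*
$$\varphi_n\otimes\eta\approx\psi_n\otimes\eta\quad\text{and}\quad\varphi_n\otimes\mathrm{id}_{\mathcal W}\approx\psi_n\otimes\mathrm{id}_{\mathcal W}.$$
*Then $\varphi_n\otimes\mathrm{id}_{\mathcal Z_0}\approx\psi_n\otimes\mathrm{id}_{\mathcal Z_0}$.*

*Proof.* Take $k_n$ from Lemma 3.1. Put $r_n=1/(2k_n+1)$, $\kappa_n^\pm=\kappa_{\pm1,r_n}$ and $\omega_n=j_{1-r_n}i$. By (2.1),
$$\omega_n\simeq k_n\kappa_n^++k_n\kappa_n^-,\qquad \mathrm{id}_{\mathcal Z_0}\simeq\kappa_n^++\omega_n.$$
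We have $\varphi_n\otimes\omega_n\simeq(\mathrm{id}_B\otimes j_{1-r_n})(\varphi_n\otimes\mathrm{id}_{\mathcal W})(\mathrm{id}_A\otimes i)$, and likewise for $\psi_n$. So the second hypothesis gives $\varphi_n\otimes\omega_n\approx\psi_n\otimes\omega_n$. Therefore
$$\begin{aligned}
\varphi_n\otimes\mathrm{id}_{\mathcal Z_0}
&\approx\big((k_n+1)\varphi_n\big)\otimes\kappa_n^++(k_n\varphi_n)\otimes\kappa_n^-\\
&\approx(\psi_n+k_n\varphi_n)\otimes\kappa_n^++(k_n\varphi_n)\otimes\kappa_n^-\\
&\approx\psi_n\otimes\kappa_n^++\varphi_n\otimes\omega_n\\
&\approx\psi_n\otimes\kappa_n^++\psi_n\otimes\omega_n\ \approx\ \psi_n\otimes\mathrm{id}_{\mathcal Z_0}.\qquad∎
\end{aligned}$$

**Theorem 5.2 (existence).** *Let $A$ be nuclear. Let $\alpha$ be a homomorphism from $A\otimes\mathcal W$ to $B\otimes\mathcal W$, and let $\beta$ be one from $A$ to $B\otimes\mathcal O_\infty$, with $\alpha_\#=\beta_\#$. Then there is a homomorphism $\varphi$ from $A\otimes\mathcal Z_0$ to $B\otimes\mathcal Z_0$ such that*
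$$\varphi\otimes\mathrm{id}_{\mathcal W}\simeq\alpha\otimes\mathrm{id}_{\mathcal Z_0},\qquad \varphi\otimes\eta\simeq\beta\otimes\mathrm{id}_{\mathcal Z_0}.$$

*Proof.* Put
$$\alpha_1=\alpha\otimes\mathrm{id}_{\mathcal Z_0},\quad \Psi=\beta\otimes\mathrm{id}_{\mathcal Z_0},\quad \Psi'=\beta\otimes\kappa_{-1,1},\quad \Phi=(\mathrm{id}_B\otimes j_1)\,\alpha\,(\mathrm{id}_A\otimes i).$$

**Step 1: properties of $\Phi$.** By Lemma 2.2(1), $i\otimes\mathrm{id}_{\mathcal W}$ is equivalent to $z\otimes w\mapsto w\otimes i(z)$. Similarly, $j_1\otimes\mathrm{id}_{\mathcal W}$ is equivalent to $w\otimes w'\mapsto j_1(w')\otimes w$. Substituting these into $\Phi\otimes\mathrm{id}_{\mathcal W}$ and using Lemma 2.2(2) gives
$$\Phi\otimes\mathrm{id}_{\mathcal W}\simeq\alpha\otimes(j_1i)\simeq\alpha\otimes\kappa_{0,1}\simeq\alpha_1.\tag{5.1}$$

The homomorphisms $(\alpha(\mathrm{id}_A\otimes i))\otimes\eta$ and $\beta\otimes i$ have the $\mathcal O_2$-stable target $B\otimes\mathcal W\otimes\mathcal O_\infty$. They agree on ideals, so they are equivalent by (P5). Applying $j_1$ gives $\Phi\otimes\eta\simeq\beta\otimes\kappa_{0,1}$. By (2.1) and Lemma 2.2(3),
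$$\Psi+\Psi'\simeq\Phi\otimes\eta,\qquad \Psi+k(\Phi\otimes\eta)\simeq\Psi\quad(k\ge1).\tag{5.2}$$

**Step 2: realizing $\Psi$.** By (5.2) and Lemma 3.2, there are asymptotically multiplicative maps $\chi_n$ from $A\otimes\mathcal Z_0$ to $B\otimes\mathcal Z_0$ with $\chi_n\otimes\eta\approx\Psi$.

**Step 3: correcting the $\mathcal W$-part.** By (P5) again,
$$(\chi_n\otimes\mathrm{id}_{\mathcal W})\otimes\eta\approx\Psi\otimes\mathrm{id}_{\mathcal W}\simeq\alpha_1\otimes\eta.$$
Lemma 3.1 gives $k_n\ge1$ with
$$\chi_n\otimes\mathrm{id}_{\mathcal W}+k_n\alpha_1\approx(k_n+1)\alpha_1.\tag{5.3}$$
Put $r_n=1/(k_n+1)$, and define
$$\varphi_n=(\chi_n+k_n\Phi)\otimes\kappa_{1,r_n}.$$
These are maps from $A\otimes\mathcal Z_0^{\otimes2}$ to $B\otimes\mathcal Z_0^{\otimes2}$. They are asymptotically multiplicative, as one checks on elementary tensors.

By (5.2) and Lemma 2.2(3),
$$\varphi_n\otimes\eta\approx\Psi\otimes\kappa_{1,r_n}\approx\Psi\otimes\mathrm{id}_{\mathcal Z_0}.$$
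By (5.1), (5.3) and Lemma 2.2(2),
$$\varphi_n\otimes\mathrm{id}_{\mathcal W}\approx\big((k_n+1)\alpha_1\big)\otimes\kappa_{1,r_n}\approx\alpha_1\otimes\kappa_{k_n+1,1}\approx\alpha_1\otimes\mathrm{id}_{\mathcal Z_0}.$$

**Step 4: convergence.** The two final expressions do not depend on $n$. So Theorem 5.1 applies to any two subsequences of $(\varphi_n)$. It follows that $(\varphi_n\otimes\mathrm{id}_{\mathcal Z_0})$ is Cauchy for every $d_F$.

By Lemma 2.1(3), it converges to a homomorphism. This limit has the required properties with $\mathcal Z_0^{\otimes3}$ in place of $\mathcal Z_0$. Transport it along one isomorphism $\mathcal Z_0^{\otimes3}\cong\mathcal Z_0$, used in both the domain and the target. ∎

**Theorem 5.3 (gluing).** *Let $A$ and $B$ be nuclear. Let*
$$\alpha:A\otimes\mathcal W\otimes\mathbb K\to B\otimes\mathcal W\otimes\mathbb K,\qquad \beta:A\otimes\mathcal O_\infty\otimes\mathbb K\to B\otimes\mathcal O_\infty\otimes\mathbb K$$
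*be isomorphisms with $\alpha_\#=\beta_\#$. Then there is an isomorphism $\varphi:A\otimes\mathcal Z_0\otimes\mathbb K\to B\otimes\mathcal Z_0\otimes\mathbb K$ with*
$$\varphi\otimes\mathrm{id}_{\mathcal W}\simeq\alpha\otimes\mathrm{id}_{\mathcal Z_0},\qquad \varphi\otimes\mathrm{id}_{\mathcal O_\infty}\simeq\beta\otimes\mathrm{id}_{\mathcal Z_0}.\tag{5.4}$$

*Proof.* First note that the class of a homomorphism $\xi$ from $C\otimes\mathcal O_\infty$ to $D\otimes\mathcal O_\infty$ is determined by that of $\xi(\mathrm{id}_C\otimes\eta)$. Indeed, the latter determines $\xi\otimes\mathrm{id}_{\mathcal O_\infty}$, because $\eta\otimes\mathrm{id}_{\mathcal O_\infty}$ is invertible. It therefore determines $\xi\otimes\eta=(\mathrm{id}_{D\otimes\mathcal O_\infty}\otimes\eta)\xi$, and hence $\xi$, by (P3).

Apply Theorem 5.2 to $\alpha$ and $\beta(\mathrm{id}_A\otimes\eta)$. By the preceding remark, the resulting homomorphism $\varphi$ satisfies (5.4). In the same way, obtain $\psi$ from $\alpha^{-1}$ and $\beta^{-1}$.

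Both $\psi\varphi$ and $\varphi\psi$ become equivalent to the identity after tensoring with $\mathrm{id}_{\mathcal W}$, and also after tensoring with $\mathrm{id}_{\mathcal O_\infty}$. By Theorem 5.1, $\varphi\otimes\mathrm{id}_{\mathcal Z_0}$ and $\psi\otimes\mathrm{id}_{\mathcal Z_0}$ are mutually inverse. Transport $\varphi\otimes\mathrm{id}_{\mathcal Z_0}$ along $\mathcal Z_0^{\otimes2}\cong\mathcal Z_0$ and apply Lemma 2.1(4). ∎

## 6. Removing the stabilization

Write $\operatorname{her}(a)$ for the hereditary subalgebra generated by a positive element $a$.

Suppose $E$ has no nonzero unital quotient. Let $a\in E$ be a strictly positive contraction and let $0<\delta<1/2$. Choose a continuous function $g\ge0$ that is nonzero exactly on $(0,\delta)$.

In the quotient by the ideal generated by $g(a)$, the image of $a$ has no spectrum in $(0,\delta)$. That quotient is therefore unital, hence zero. So $g(a)$ is full, and it is orthogonal to $(a-\delta)_+$. For some $k$ we thus have
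$$[(a-\delta)_+]\le k[g(a)],\qquad\text{and hence}\qquad(k+1)[(a-\delta)_+]\le k[a].\tag{6.1}$$

The next lemma follows Robert's argument with nilpotent elements [Ro2].

**Lemma 6.1.** *Let $E$ be $\mathcal Z$-stable with no nonzero unital quotient. For every $x\in E$ and $\varepsilon>0$, there is a unitary $u\in E^\dagger$ with $\|x-u|x|\|<\varepsilon$.*

*Proof.* By polar decomposition, it suffices to approximate $x$ by invertible elements. By (P3), it suffices to do so for $x\otimes1$ in $(E\otimes\mathcal Z)^\dagger$. By density we may assume $x\in\operatorname{her}((a-2\delta)_+)$ for some $\delta$.

Choose a positive contraction $h\in C^*((a-\delta)_+)$ with $hx=xh=x$. Then $hg(a)=0$ and $[h]\le k[g(a)]$, with $k$ as in (6.1).

Take $\psi:M_{2k}\to\mathcal Z$ as in (P4). Let $t=\psi^{1/2}\big(\sum_l e_{l+1,l}\big)$, using the functional calculus for order zero maps. Then $t$ is nilpotent, and
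$$c:=1-tt^*=1-\psi(1)+\psi(e_{11})$$
satisfies $k[c]\le2k[\psi(e_{11})]\le[1]$. Hence $h\otimes c\precsim g(a)\otimes1$. Given $\varepsilon'>0$, choose $y\in E\otimes\mathcal Z$ with
$$y^*y=(h\otimes c-\varepsilon')_+,\qquad yy^*\in\operatorname{her}(g(a)\otimes1).$$
Put
$$N_1=x\otimes t+(x\otimes1)y^*,\qquad N_2=h\otimes t^*+y.$$
Orthogonality gives $y^*N_1=0$ and $N_2y=0$. Thus $N_1^2=(x\otimes t)N_1$ and $N_2^2=N_2(h\otimes t^*)$, so both elements are nilpotent. Also,
$$N_1N_2=x\otimes tt^*+(x\otimes1)y^*y$$
is within $\varepsilon'\|x\|$ of $x\otimes1$. Adding a small nonzero scalar to each nilpotent factor makes it invertible. ∎

The following back-and-forth argument is modelled on [CEI].

**Lemma 6.2.** *Let $a,b$ be Cuntz equivalent positive contractions in a C\*-algebra $D$. Suppose $\operatorname{her}(a)$ and $\operatorname{her}(b)$ are $\mathcal Z$-stable and have no nonzero unital quotients. Then there is an isomorphism $\operatorname{her}(a)\to\operatorname{her}(b)$ preserving every trace in $T(D)$.*

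*Proof.* For a contraction $v\in\overline{bDa}$, put
$$L(v)=\|(1-v^*v)a\|,\qquad L'(v)=\|(1-vv^*)b\|.$$
Functional calculus gives $\|(1-|v|)a\|\le L(v)$ and $\|(1-|v^*|)b\|\le L'(v)$.

*Claim.* Given $v$ and $\varepsilon>0$, there is a contraction $w\in\overline{bDa}$ with
$$L'(w)\le\varepsilon,\qquad L(w)\le L(v)+\varepsilon,$$
$$\|(w-v)a\|\le L(v)+\varepsilon,\qquad\|(w-v)^*b\|\le2L'(v)+\varepsilon.$$

Since $b\precsim a$, for every continuous $f:[0,1]\to[0,1]$ vanishing near $0$ there is $w_0\in\overline{bDa}$ with $w_0w_0^*=f(b)$. Choose $f$ so that $f(b)$ is nearly a left unit for $b$ and $v$. Then $w_0^*v\in\operatorname{her}(a)$, and $|w_0^*v|$ is close to $|v|$.

Apply Lemma 6.1 to $w_0^*v$ to get a unitary $u\in\operatorname{her}(a)^\dagger$, and put $w=w_0u$. In this way the elements
$$ww^*b-b,\qquad ww^*v-v,\qquad w^*v-|v|$$
can be made arbitrarily small. So can $w|v|-v$ and $(1-w^*w)|v|$, as a consequence. Up to arbitrarily small errors, we then have
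$$\begin{aligned}
(w-v)a&=w(1-|v|)a,\\
(1-w^*w)a&=(1-w^*w)(1-|v|)a,\\
(w-v)^*b&=w^*(1-vv^*)b-v^*(1-|v^*|)b.
\end{aligned}$$
This proves the claim. By symmetry, it also holds with $a$ and $b$ interchanged and adjoints taken.

Start with $v_0=0$. Obtain $v_n$ from $v_{n-1}$ by applying the two versions of the claim alternately, with $\varepsilon=2^{-n}$. For $n\ge2$, both $L(v_n)$ and $L'(v_n)$ are at most $3\cdot2^{-n}$. Hence $(v_na)$ and $(v_n^*b)$ converge.

It follows that $v_nx$ converges and $v_n^*v_nx\to x$ for every $x\in\operatorname{her}(a)$. The symmetric statements hold on $\operatorname{her}(b)$. So $\lambda(x)=\lim_nv_nxv_n^*$ is an isomorphism, with inverse $y\mapsto\lim_nv_n^*yv_n$.

For $x\ge0$, the element $z=\lim_nv_nx^{1/2}$ satisfies $z^*z=x$ and $zz^*=\lambda(x)$. Thus $\lambda$ preserves traces. ∎

**Proposition 6.3.** *Let $A$ and $B$ be exact and $\mathcal Z$-stable, with no nonzero unital quotients. Let $\varphi:A\otimes\mathbb K\to B\otimes\mathbb K$ be an isomorphism with $\Sigma_A(\tau\varphi)=\Sigma_B(\tau)$ for all $\tau\in T(B)$. Then some isomorphism $A\to B$ induces the same map on traces as $\varphi$.*

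*Proof.* Let $a\in\varphi(A)$ and $b\in B$ be strictly positive contractions of these two hereditary subalgebras of $B\otimes\mathbb K$. By hypothesis, $d_\tau(a)=d_\tau(b)$ for all $\tau$. By (6.1), for each $\delta$ there is $k$ with
$$d_\tau((a-\delta)_+)\le\tfrac{k}{k+1}\,d_\tau(b)\qquad(\tau\in T(B)).$$
By (P4), $(a-\delta)_+\precsim b$ for each $\delta$, so $a\precsim b$. Symmetrically, $b\precsim a$. Apply Lemma 6.2. ∎

## 7. Proofs of the main theorems

**Proof of Theorem B.** Theorem 4.1 gives (i)⇒(ii). Conversely, tensoring (ii) with $\mathcal O_\infty$ gives $A\otimes\mathcal O_\infty\otimes\mathbb K\cong A\otimes\mathcal O_2\otimes\mathbb K$. Then (i) follows from (P3).

The ideals of $A\otimes\mathcal O_\infty$ are the algebras $I\otimes\mathcal O_\infty$, and each is KK-equivalent to $I$. So the statement for nuclear $A$ follows from (P5).

If $A\cong A\otimes\mathcal W$, then $A$ is $\mathcal Z$-stable and satisfies (i). Its nonzero quotients have the form $(A/I)\otimes\mathcal W$, so they are not unital.

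Conversely, suppose $A$ has these three properties. Let $a\in A$ and $w\in\mathcal W$ be strictly positive contractions. By Theorem 4.1, there is an isomorphism $A\otimes\mathcal W\otimes\mathbb K\to A\otimes\mathcal Z\otimes\mathbb K$ taking $a\otimes w$ to an element $b$ with
$$[b]=[a\otimes\iota(w)]\le[a\otimes1].$$
Since $d_{\tau_{\mathcal Z}}(\iota(w))=1$, (P4) gives $m[1]\le(m+1)[\iota(w)]$ in $\mathrm{Cu}(\mathcal Z)$ for all $m$. Given $\delta$, take $k$ as in (6.1) and $m>k$. Then
$$m(k+1)\,[(a-\delta)_+\otimes1]\le mk\,[a\otimes1]\le(m+1)k\,[b].$$
Since $m(k+1)>(m+1)k$, almost unperforation gives $(a-\delta)_+\otimes1\precsim b$. Hence $b$ is Cuntz equivalent to $a\otimes1$. By Lemma 6.2,
$$A\otimes\mathcal W\cong\operatorname{her}(b)\cong\operatorname{her}(a\otimes1)=A\otimes\mathcal Z\cong A.\qquad∎$$

**Proof of Theorem A.** Necessity is clear in each case. Let $\gamma:T(A)\to T(B)$ be a cone isomorphism.

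By (P3), (P5) and Theorem 4.1,
$$\vartheta_A=(\mathrm{id}_A\otimes\eta_{\mathcal Z})^{-1}(\mathrm{id}_A\otimes\iota)$$
is an invertible homomorphism from $A\otimes\mathcal W$ to $A$. It satisfies $\tau\vartheta_A=\tau\otimes\tau_{\mathcal W}$ for $\tau\in T(A)$. Define $\vartheta_B$ likewise, and take $\alpha$ from (P7).

By Lemma 2.1(4), $\vartheta_B\alpha\vartheta_A^{-1}$ gives an isomorphism $\varphi:A\otimes\mathbb K\to B\otimes\mathbb K$ with $\gamma(\tau)\varphi=\tau$. This proves (1). Proposition 6.3 then gives (2).

For (3), $K_0(A)=0$ forces $\tau(1_A)\in\{0,\infty\}$ for all $\tau\in T(A)$. By (P4), $1_A\oplus1_A\precsim1_A$, and the same holds for $B$. So $\varphi(1_A)$ and $1_B$ are full properly infinite projections in $B\otimes\mathbb K$ with the same class in $K_0(B)=0$. By Cuntz's theorem such projections are Murray–von Neumann equivalent [Rø1, Proposition 4.1.4]. Conjugating $\varphi|_A$ by a partial isometry implementing this equivalence finishes the proof. ∎

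**Proof of Theorem C and Corollary D.** Necessity is clear. Suppose $A$ and $B$ are KK-equivalent along $\gamma$.

Take $\alpha$ from (P7). Evaluating its trace identity at the traces $\tau_I$ shows that $\alpha_\#=\gamma_\#$. Tensor the $KK(X)$-equivalence with $\mathcal O_\infty\otimes\mathbb K$ and apply (P6). This gives an isomorphism $\beta:A\otimes\mathcal O_\infty\otimes\mathbb K\to B\otimes\mathcal O_\infty\otimes\mathbb K$ with $\beta_\#=\gamma_\#$.

Let $\varphi$ be given by Theorem 5.3. Evaluate the first relation of (5.4) at $\gamma(\tau)\otimes\tau_{\mathcal Z_0}\otimes\tau_{\mathcal W}$. Since tensoring a trace with $\tau_{\mathcal W}$ is injective,
$$(\gamma(\tau)\otimes\tau_{\mathcal Z_0})\varphi=\tau\otimes\tau_{\mathcal Z_0}\qquad(\tau\in T(A)).$$

It remains to remove the factor $\mathcal Z_0$ without changing traces. Write $A=A'\otimes\mathcal Z_0$. Fix isomorphisms $\mu:\mathcal Z_0\to\mathcal Z_0\otimes\mathcal Z_0$ and $\nu:\mathcal W\to\mathcal Z_0\otimes\mathcal W$, and put $\mu_A=\mathrm{id}_{A'}\otimes\mu:A\to A\otimes\mathcal Z_0$.

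By Lemma 2.2(1), $\mu\otimes\mathrm{id}_{\mathcal W}\simeq\mathrm{id}_{\mathcal Z_0}\otimes\nu$. Hence $\mu_A\otimes\mathrm{id}_{\mathcal W}\simeq\mathrm{id}_A\otimes\nu$. Evaluating at $\tau\otimes\tau_{\mathcal Z_0}\otimes\tau_{\mathcal W}$ gives $(\tau\otimes\tau_{\mathcal Z_0})\mu_A=\tau$. Define $\mu_B$ in the same way.

Then $\mu_B^{-1}\varphi\mu_A$ is a stable isomorphism inducing $\gamma$. A $\mathcal Z_0$-stable algebra is $\mathcal Z$-stable and has no nonzero unital quotient. So, if $\gamma$ preserves scales, Proposition 6.3 gives an isomorphism $A\to B$ inducing $\gamma$.

Corollary D is the case where $X$ is a point. It uses only the simple case of (P7). ∎

**Remark (the hypotheses of Theorem A).** KK-contractibility of the algebra alone does not suffice. The algebras $C_0((0,1])\otimes\mathcal W$ and $C_0((0,1])\otimes\mathcal Z_0$ are contractible, nuclear and $\mathcal Z$-stable. They have the same scaled trace cone and no nonzero unital quotients, but their simple quotients have different K-theory. The condition on unital quotients in part (2) cannot be dropped either, as $\mathcal O_2$ and $\mathcal O_2\otimes\mathbb K$ show.
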